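\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{maintheo}[lem]{Main Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fait}[lem]{Fact}
\newtheorem{conj}[lem]{Conjecture}

\newcommand{\PSL}{{\rm PSL}}
\newcommand{\acl}{{\rm acl}}
\newcommand{\dcl}{{\rm dcl}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}

\begin{document}

\title{Bad groups in two wider senses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple superstable group of Lascar rank $\omega^\alpha\cdot 3$ is isomorphic to $\PSL_2(K)$ for an algebraically closed field $K$. More generally, this holds for any simple stable group whose generic type has weight at most 3 and is nonorthogonal to a regular type. We also prove a conjecture of Deloro and Wiscons: a simple group of finite Morley rank with nilpotent Borel subgroups has no involution.
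\end{abstract}
\maketitle

\section{Introduction}

Stability theory attaches ordinal-valued dimensions to the definable sets of many structures. In a superstable structure the natural one is the {\em Lascar rank} $U$. An algebraically closed field in the language of rings has Lascar rank 1, whereas a differentially closed field has Lascar rank $\omega$. The rank of a simple group has a very special form. Throughout the paper, simple groups are nonabelian.

\begin{fait}[Berline and Lascar, \cite{BL86}]
An infinite simple superstable group has Lascar rank $\omega^\alpha\cdot n$ for an ordinal $\alpha$ and a positive integer $n$.
\end{fait}

The integer $n$ plays the part of the dimension of an algebraic group. The following conjecture was made by Cherlin for $\omega$-stable groups \cite{Che79}, and was studied by Berline for superstable groups \cite{Ber86}.

\begin{conj}\label{conjC}
An infinite simple superstable group is algebraic over an algebraically closed field.
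\end{conj}

The case $\alpha=0$ is the Cherlin--Zilber Conjecture on groups of finite Morley rank; see \cite{Tent} for its present state. Cherlin showed that $n\geq 3$ in this case, and that for $n=3$ the only alternative to $\PSL_2(K)$ is a {\em bad group}, one with no definable subgroup of rank 2. Berline \cite{Ber86} carried this analysis over to every $\alpha$, and Hrushovski \cite{Hru89} classified the groups acting on a regular type in any stable theory. In each setting the bad groups remained. Those of finite rank were eliminated in 2016.

\begin{fait}[Fr\'econ, \cite{Fre18}]
A simple group of Morley rank 3 is isomorphic to $\PSL_2(K)$ for an algebraically closed field $K$.
\end{fait}

The later developments of Fr\'econ's method by Poizat and Wagner \cite{PW16,Wag17} and by Clausen and Tent \cite{CT21} all concern finite Morley rank. To our knowledge, Conjecture \ref{conjC} has remained open for $n=3$ and every $\alpha>0$. We settle this case, and superstability turns out to be unnecessary.

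\begin{maintheo}\label{main}
Let $G$ be a definably simple group, definable in a stable structure. Suppose that the generic type of $G$ is nonorthogonal to some regular type and has weight at most 3. Then $G\simeq\PSL_2(K)$ for an algebraically closed field $K$.
\end{maintheo}

In a superstable theory, every nonalgebraic type is nonorthogonal to a regular type, and a type of rank $\omega^\alpha\cdot n$ has weight at most $n$. So we obtain the announced case of the conjecture.

\begin{cor}
For every ordinal $\alpha$, a simple superstable group of Lascar rank $\omega^\alpha\cdot 3$ is isomorphic to $\PSL_2(K)$ for an algebraically closed field $K$.
\end{cor}

There is a second way to widen the notion of a bad group. One keeps the Morley rank finite, lets it be arbitrary, and asks only that the Borel subgroups be nilpotent. When {\em all} proper definable connected subgroups are nilpotent, such a simple group has no involution, by Corredor \cite{Cor89} and Borovik and Poizat \cite{BP90}. Deloro and Wiscons \cite{DW20} obtained the same conclusion when the Borel subgroups are nilpotent and are conjugate in every definable connected subgroup. They conjectured that conjugacy is not needed \cite[\S 1.2]{DW20}, and we prove this too.

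\begin{theo}\label{thnil}
A simple group of finite Morley rank whose Borel subgroups are nilpotent is finite or has no involution. Consequently, every infinite simple group of finite Morley rank with an involution interprets an algebraically closed field.
\end{theo}

The proof of the Main Theorem rests on Fr\'econ's key observation. The commutator $[x,y]$ does not change when $x$ slides along a coset of the centralizer of $y$, or $y$ along a coset of the centralizer of $x$. Yet its conjugacy class cannot be constant, because $[y,x]=[x,y]^{-1}$. In dimension 3, the two sliding motions therefore sweep out a plane.

In \S\ref{secline} we show that, in a counterexample, two points lie on a unique line. In \S\ref{secproj} we eliminate involutions. This step follows Nesin \cite{Nes89}, in the three-dimensional form used in \cite{DW20}. In \S\ref{secplane} we construct a plane and derive from it an involutive automorphism, which gives the contradiction. The use of the symmetry of a plane about its points is taken from \cite{Fre18,PW16,Wag17}. Theorem \ref{thnil} is proved in \S\ref{secnil}, which can be read independently.

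\subsection*{What changes in infinite rank}

\begin{itemize}
\item Sets of dimension 0 may be infinite. Thus we cannot assume that Borel subgroups are self-normalizing, which Fr\'econ uses from his first lemma onwards. Our argument never needs it.
\item There is no Morley degree, and a fiber of the commutator map might split into infinitely many surfaces. Our planes are types rather than definable sets. The new point is Proposition \ref{proinv}: the canonical base of a plane has dimension 0 over the commutator, and for this reason sliding cannot move it.
\item Groups of weight 4 or more are not covered. Even the existence of simple groups of Morley rank 4 is left open.
\end{itemize}

\section{Background material}

Our references for stability theory are \cite{Pil96,Poi87,Wag97}. Until the end of \S\ref{secplane}, the group $G$ is as in the Main Theorem. The class of groups $\PSL_2(K)$, with $K$ algebraically closed, is closed under elementary equivalence. So we may work in a monster model, with imaginaries. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$.

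\subsection{Dimension}

Let $p$ be a regular type nonorthogonal to the generic type of $G$. We name the elements of a small saturated model over which $G$ and $p$ are defined. By a theorem of Hrushovski, $G$ has an infinite definable quotient which is $p$-internal \cite[Chapter 7]{Pil96}. As $G$ is definably simple, $G$ itself is $p$-internal.

Every element considered below is algebraic over a finite tuple from $G$, so its type over any set is $p$-simple. We denote by $\dim(a/E)$ the $p$-weight of $\tp(a/E)$. The dimension of a type-definable set is the largest dimension of its elements over the defining parameters.

We call a stationary type {\em pure} if each of its forking extensions has smaller dimension. These are the $p$-semi-regular types, together with the algebraic ones. A {\em pure group} is a connected type-definable group whose generic type is pure. In a simple superstable group of rank $\omega^\alpha\cdot n$, one may read $\dim$ as the coefficient of $\omega^\alpha$ in the Lascar rank, and ``pure'' as ``of rank $\omega^\alpha\cdot m$ for some $m$''.

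\begin{fait}[{\cite[Chapter 7]{Pil96}, \cite[Chapter 3]{Wag97}}]\label{fdim}
\leavevmode
\begin{enumerate}
\item Dimension is finite, and $\dim(ab/E)=\dim(a/Eb)+\dim(b/E)$. It vanishes on algebraic types, does not increase under extension, and is preserved by nonforking extension.
\item The generic types of a type-definable group $H$ have dimension $\dim H$. If $L$ is a relatively definable subgroup, then $\dim H=\dim L+\dim H/L$.
\item Every type-definable group $H$ has a pure subgroup $H^c$ of the same dimension, its $p$-connected component.
\item A pure type of dimension $n$ has weight $n$. If $n=1$, it is regular.
\end{enumerate}
\end{fait}

\begin{lem}\label{lpure}
Let $\tp(a/E)$ be pure.
\begin{enumerate}
\item If $\tp(b/Ea)$ is pure, then so is $\tp(ab/E)$.
\item If $e\in\dcl(Ea)$, then $\tp(e/E)$ is pure. If moreover $\dim(e/E)=0$, then $e\in\acl(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
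(1) The type is stationary. If $ab$ forks with $F\supseteq E$, then $a$ forks with $F$ over $E$, or $b$ forks with $F$ over $Ea$. In both cases the dimension drops.

(2) The type is stationary. Suppose $\dim(e/F)=\dim(e/E)$ with $F\supseteq E$. We may take $a$ independent from $F$ over $Ee$. Then $\dim(a/F)=\dim(a/E)$ by additivity, so $a$, and hence $e$, is independent from $F$ over $E$. If $\dim(e/E)=0$, then $\dim(a/Ee)=\dim(a/E)$. So $a$ is independent from $e$ over $E$, and $e\in\acl(E)$.
\end{proof}

\begin{lem}\label{lgen}
Let $H$ be a group, type-definable over $E$.
\begin{enumerate}
\item If $H$ is pure, then $a\in H$ is generic over $E$ if and only if $\dim(a/E)=\dim H$. In particular, its proper type-definable subgroups have smaller dimension.
\item $H^c$ is the only pure subgroup of $H$ of dimension $\dim H$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $\dim(a/E)=\dim H$, and let $g\in H$ be generic over $Ea$. Then $ga$ is generic over $E$, and $\dim(ga/Eg)=\dim H$. By purity $ga$ is generic over $Eg$, so $a$ is generic.

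(2) Let $L$ be such a subgroup, and let $R$ be a relatively definable subgroup of $H$ containing $H^c$. Since $\dim H/R=0$, we have $\dim(L\cap R)=\dim L$, so $L\leq R$ by (1). Now $H^c$ is the intersection of these subgroups $R$. Hence $L\leq H^c$, and equality follows from (1).
\end{proof}

\begin{lem}\label{lsimple}
The group $G$ has no proper nontrivial type-definable normal subgroup. It is pure, and $1\leq \dim G\leq 3$.
\end{lem}

\begin{proof}
A proper type-definable normal subgroup lies in a proper definable subgroup $R$. It then lies in $\bigcap_{g\in G}R^g$, which is definable by the Baldwin--Saxl condition, hence trivial. We have $\dim G>0$ by the choice of $p$. So the normal subgroup $G^c$ equals $G$, and $\dim G$ is the weight of the generic type.
\end{proof}

\subsection{Bad groups}

\begin{fait}\label{fsmall}
\leavevmode
\begin{enumerate}
\item {\rm (Poizat, \cite{Poi83})} A connected type-definable stable group with a regular generic type is abelian.
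\item {\rm (Reineke, see \cite{Poi87})} In a stable group with more than two elements, the nontrivial elements are not all conjugate.
\item {\rm (Hrushovski, \cite{Hru89})} Suppose that a definably simple stable group with a semi-regular generic type acts definably and transitively on a set whose generic type is regular. Then the group is isomorphic to $\PSL_2(K)$ for an algebraically closed field $K$.
\end{enumerate}
\end{fait}

{\em From now on, we suppose that $G$ is a counterexample to the Main Theorem.}

\begin{lem}\label{lbad}
We have $\dim G=3$, and every proper type-definable subgroup of $G$ has dimension at most 1. Some nontrivial element has a centralizer of dimension 1.
\end{lem}

\begin{proof}
Let $n=\dim G$, and let $H$ be a proper definable subgroup. Then $\dim H\neq n$ by Lemma \ref{lgen}. If $\dim H=n-1$, the generic type of $G/H$ is pure of dimension 1 by Lemma \ref{lpure}, hence regular. This contradicts Fact \ref{fsmall} (3). So $\dim H\leq n-2$. The same bound holds for proper type-definable subgroups, since each lies in a proper definable one.

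If $\dim C_G(g)=0$, then the conjugacy class of $g$ has dimension $n$ and contains the generic type. By Fact \ref{fsmall} (2), this cannot happen for all $g\neq 1$. As $Z(G)=1$, we get $1\leq\dim C_G(g)\leq n-2$ for some $g\neq 1$, and $n=3$.
\end{proof}

\section{Lines}\label{secline}

\begin{defi}
A {\em Borel subgroup} of $G$ is a pure subgroup of dimension 1. A {\em line} is a coset of a Borel subgroup.
\end{defi}

Borel subgroups exist by Lemma \ref{lbad}, and they are abelian by Fact \ref{fsmall} (1). By Lemmas \ref{lgen} and \ref{lbad}, a proper definable subgroup contains at most one of them. The set of lines is invariant under left and right translations.

\begin{prop}\label{proborel}
The Borel subgroups are definable, conjugate and equal to their centralizers. Each $g\neq 1$ lies in exactly one Borel subgroup $A_g$, and $\dim C_G(g)=1$.
\end{prop}

\begin{proof}
Let $A$ be a Borel subgroup. By the chain condition on centralizers, $C_G(A)$ is definable. It is proper, so $A=C_G(A)^c$. Hence $N_G(A)=N_G(C_G(A))$ is definable, and it has dimension 1. If $A'$ is another Borel subgroup, then
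\begin{equation}\label{eqTI}
C_G(A)\cap C_G(A')=1,
\end{equation}
because the centralizer of a nontrivial element cannot contain both $A$ and $A'$.

Let $b\in C_G(A)$, and let $E$ be a set containing $b$ over which $A$ is defined. Choose $a\in A$ generic over $E$, and $g\in G$ generic over $Ea$. We claim that $z=(ba)^g$ is generic over $E$. By (\ref{eqTI}), the coset $e=N_G(A)g$ belongs to $\dcl(Ez)$. Therefore
$$\dim(z/E)=\dim(e/E)+\dim(z/Ee)\geq 2+\dim(z/Eg)=3,$$
which proves the claim.

Fix a Borel subgroup $A_0$. The claim for $A=A_0$ and $b=1$ shows that every element which is generic over the parameters of $A_0$ lies in a conjugate of $A_0$. Now let $A$ and $b$ be arbitrary, and put the parameters of $A_0$ in $E$. We find that $ba\in A_0^h$ for some $h\in G$. By (\ref{eqTI}) we have $A_0^h=A$, and so $b\in A$. Thus $A$ is conjugate to $A_0$, and $A=C_G(A)$ is definable.

Finally let $g\neq 1$. If $\dim C_G(g)=0$, the class of $g$ contains the generic type. Then $g$ lies in a conjugate of $A_0$, which centralizes it, a contradiction. So $C_G(g)$ has dimension 1 and contains a Borel subgroup $A$, and $g\in C_G(A)=A$. Uniqueness follows from (\ref{eqTI}).
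\end{proof}

\begin{cor}\label{corline}
Two distinct elements $x$ and $y$ of $G$ lie on a unique line, namely $A_{xy^{-1}}y$.
\end{cor}

\section{A projective space?}\label{secproj}

Let $I$ be the set of involutions of $G$. We show that if $I$ were nonempty, the lines would turn $G$ into a projective space, and that this is impossible. For $k\in I$, let $k^\perp$ be the set of involutions different from $k$ which commute with $k$.

\begin{lem}\label{linvert}
If an involution $i$ normalizes a Borel subgroup $A$ and $i\notin A$, then $i$ inverts $A$.
\end{lem}

\begin{proof}
The kernel of the endomorphism $a\mapsto a^{-1}a^i$ of $A$ is proper, since $i\notin C_G(A)$. So the kernel has dimension 0, and the image has dimension 1. By Lemma \ref{lgen} the image is $A$. Its elements are inverted by $i$.
\end{proof}

\begin{lem}\label{lpolar}
Suppose that $I\neq\emptyset$.
\begin{enumerate}
\item Every Borel subgroup contains exactly one involution.
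\item For $k\in I$, the set $k^\perp$ is the set of involutions inverting $A_k$, and it is a coset of $A_k$.
\item The set $I$, with the lines $k^\perp$, is a projective plane. The map $k\mapsto k^\perp$ is a polarity of this plane, and $k\notin k^\perp$ for all $k\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
By conjugacy, every Borel subgroup contains an involution. Let $i$ and $j$ be involutions with $A_i\neq A_j$, and put $A=A_{ij}$. Both $i$ and $j$ invert $ij$, so they normalize $A$. Neither lies in $A$, for otherwise both would. Hence both invert $A$.

Let $k$ and $k'$ be involutions of $A$. They commute with $i$, so they normalize $A_i$, and they invert it by Lemma \ref{linvert}. Thus $kk'\in A\cap C_G(A_i)=1$. This proves (1), and shows that every Borel subgroup is inverted by some involution.

An element of $k^\perp$ normalizes $A_k$ and lies outside it, so it inverts $A_k$. Conversely, an involution $w$ inverting $A_k$ commutes with $k$. It differs from $k$, since $A_k$ is infinite and has only one involution. As $C_G(A_k)=A_k$, the involutions inverting $A_k$ form the coset $wA_k$. This proves (2).

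Distinct involutions $i$ and $j$ lie in distinct Borel subgroups. By the above, they belong to $k^\perp$ exactly when $k$ is the involution of $A_{ij}$. Since the relation $i\in k^\perp$ is symmetric, two distinct lines $k^\perp$ and $l^\perp$ also meet in exactly one point. This proves (3).
\end{proof}

\begin{prop}\label{proinvol}
The group $G$ has no involution.
\end{prop}

\begin{proof}
Suppose that $I\neq\emptyset$. By Lemma \ref{lpolar}, every translate $xI$ contains the line through any two of its points, and is a projective plane.

Any three noncollinear points lie in such a translate. Indeed, we may assume that they are $1$, $g$ and $h$, with $A_g\neq A_h$. Let $k$ and $l$ be the involutions of $A_g$ and $A_h$, and let $x\in k^\perp\cap l^\perp$. Then $A_g=xk^\perp$ and $A_h=xl^\perp$ are contained in $xI$.

So Veblen's axiom holds, and $G$ is a projective space properly containing the plane $I$. By the Veblen--Young theorem, $I$ is Desarguesian. It is therefore coordinatized by a definable division ring $K$.

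The group $K^*$ is in definable bijection with a Borel subgroup deprived of two points. Hence, over any model containing the parameters, it has a unique type of dimension 1, and this type is pure. It follows that $K^*$ is a pure group of dimension 1, and $K$ is commutative by Fact \ref{fsmall} (1). The squares form a subgroup of $K^*$ of dimension 1, so every element of $K$ is a square. Moreover $K$ has no definable automorphism of order 2, as its fixed field $F$ would satisfy $2\dim F=\dim K=1$.

By the Birkhoff--von Neumann theorem, the polarity of $I$ comes from a nondegenerate reflexive sesquilinear form on $K^3$, relative to an automorphism $\tau$ of $K$ with $\tau^2=1$. Since the polarity is definable, so is $\tau$. Thus $\tau=1$, and the form is symmetric or alternating. As all elements of $K$ are squares, it has a nonzero isotropic vector. This gives $k\in I$ with $k\in k^\perp$, a contradiction.
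\end{proof}

\begin{cor}\label{correal}
Every element of $G$ has a unique square root, and no nontrivial element is conjugate to its inverse.
\end{cor}

\begin{proof}
On a Borel subgroup, squaring is an injective endomorphism, and it is onto by Lemma \ref{lgen}. Any square root of $g\neq 1$ lies in $A_g$. This gives the first assertion. If $g^h=g^{-1}$, then $g$ commutes with $h^2$, hence with its unique square root $h$. So $g^2=1$ and $g=1$.
\end{proof}

\section{Planes}\label{secplane}

A {\em generic pair} is a pair of independent generic elements of $G$. All generic pairs have the same type, which is pure of dimension 6.

Let $(x,y)$ be a generic pair, and let $b\in A_x$ be generic over $x,y$. Then $y$ is generic over $x,b$, so $(x,by)$ is again a generic pair. Likewise, $(ax,y)$ is a generic pair when $a\in A_y$ is generic over $x,y$. We say that these two pairs are obtained from $(x,y)$ by {\em sliding}. As in \cite{Fre18}, the essential point is that
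$$[x,by]=[x,y]=[ax,y].$$

\begin{lem}\label{lcomm}
Let $(x,y)$ be a generic pair and $c=[x,y]$. Then $\dim(x/c)=2$.
\end{lem}

\begin{proof}
We have $c\neq 1$. Let $e\in\dcl(c)$ be the conjugacy class of $c$, seen as an imaginary element. If $\dim(e)=0$, then $e$ is algebraic by Lemma \ref{lpure}, so it lies in the base model. Since $(y,x)$ has the same type as $(x,y)$, the element $[y,x]=c^{-1}$ would lie in the class $e$. This contradicts Corollary \ref{correal}. Hence $\dim(e)\geq 1$.

Let $g$ be generic over $x,y$. Then $(x^g,y^g)$ is a generic pair, and its commutator $c^g$ lies in $e$. So
$$\dim(c/e)=\dim(c^g/e)\geq\dim(c^g/c)=2.$$
Therefore $\dim(c)=3$ and $\dim(x,y/c)=3$.

The coset $C_G(x)y$ is determined by $x$ and $c$, so $\dim(y/x,c)\leq 1$. Sliding gives the reverse inequality, since $\dim(y/x,c)=\dim(by/x,c)\geq\dim(b/x,y)=1$. The result follows by additivity.
\end{proof}

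Given a generic pair $(x,y)$, we slide twice. We choose
\begin{equation}\label{eqab}
b\in A_x \text{ generic over } x,y,\qquad\text{then}\qquad a\in A_{by}\text{ generic over } x,y,b.
\end{equation}
Then $(ax,by)$ is a generic pair with the same commutator as $(x,y)$.

\begin{lem}\label{lcone}
The type $\tp(ax/x,y)$ does not depend on the choices in {\rm (\ref{eqab})}, and it is pure of dimension 2.
\end{lem}

\begin{proof}
The type $\tp(b,a/x,y)$ is uniquely determined, and it is pure of dimension 2 by Lemma \ref{lpure}. The element $by$ lies on the lines $A_xy$ and $A_a$. These lines are distinct, since $1\notin A_xy$. By Corollary \ref{corline}, we have $b\in\dcl(x,y,a)$. So $ax$ and the pair $(b,a)$ are interdefinable over $x,y$.
\end{proof}

\begin{defi}
The {\em plane} of the generic pair $(x,y)$ is the global nonforking extension $\bq(x,y)$ of $\tp(ax/x,y)$. We denote its canonical base by $\kappa(x,y)$.
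\end{defi}

The group $G$ acts on global types by left and right translations, and inversion acts on them too. A plane is made of lines through $x$, so it is symmetric about $x$.

\begin{lem}\label{lsym}
For every generic pair $(x,y)$, we have $x\cdot\bq(x,y)^{-1}\cdot x=\bq(x,y)$.
\end{lem}

\begin{proof}
We have $x(ax)^{-1}x=a^{-1}x$, and $a^{-1}$ is also generic in $A_{by}$ over $x,y,b$.
\end{proof}

\begin{lem}\label{lbase}
Every finite tuple $e$ from $\kappa(x,y)$ satisfies $\dim(e/[x,y])=0$.
\end{lem}

\begin{proof}
Put $c=[x,y]$. We have $e\in\dcl(x,y)$. Moreover $e\in\dcl(\bar z)$ for a finite Morley sequence $\bar z=(z_1,\ldots,z_r)$ of $\tp(ax/x,y)$. Each $z_i$ is the first entry of a generic pair with commutator $c$, so $\dim(z_i/c)=2$ by Lemma \ref{lcomm}. On the other hand, $\dim(\bar z/x,y)=2r$ by Lemma \ref{lcone}. Hence
$$2r\geq\dim(\bar z/c)=\dim(e/c)+\dim(\bar z/c,e)\geq\dim(e/c)+2r.\qedhere$$
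\end{proof}

\begin{prop}\label{proinv}
Sliding does not change the plane of a generic pair.
\end{prop}

\begin{proof}
We treat the sliding of $y$; the argument for $x$ is the same. Let $b\in A_x$ be generic over $x,y$. The base $\kappa(x,by)$ is contained in $\dcl(x,y,b)$. By Lemma \ref{lbase}, its finite tuples have dimension 0 over $[x,by]=[x,y]$, hence over $x,y$. As $\tp(b/x,y)$ is pure, Lemma \ref{lpure} gives $\kappa(x,by)\subseteq\acl(x,y)$.

Any other $b_1\in A_x$ which is generic over $x,y$ is the image of $b$ under an automorphism fixing $\acl(x,y)$ pointwise. This automorphism sends $\bq(x,by)$ to $\bq(x,b_1y)$. It also fixes $\bq(x,by)$, since it fixes its canonical base. So we have shown:
\begin{equation}\label{eqconst}
\bq(x,by)\text{ is the same for all } b\in A_x \text{ generic over } x,y.
\end{equation}

We have $\dim(x,y,b)=7$, so $\dim(b/x,by)=1$. Thus $b^{-1}$ is generic in $A_x$ over $x,by$. Let $b'\in A_x$ be generic over $x,y,b$. We apply (\ref{eqconst}) first to the generic pair $(x,by)$ and then to $(x,y)$:
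$$\bq(x,y)=\bq(x,b^{-1}\cdot by)=\bq(x,b'\cdot by)=\bq(x,by).\qedhere$$
\end{proof}

\begin{prop}\label{proaut}
There is a definable automorphism $\sigma$ of $G$ which inverts a Borel subgroup and satisfies $\sigma^2=1$.
\end{prop}

\begin{proof}
We fix a generic pair $(x,y)$, and put $\bq=\bq(x,y)$ and $\br=\bq\cdot x^{-1}$. By Lemma \ref{lsym}, we have $\br^{-1}=\br$.

Let $b$ and $a$ be as in (\ref{eqab}). Proposition \ref{proinv}, applied twice, gives $\bq=\bq(ax,by)$. By Lemma \ref{lsym} for the pair $(ax,by)$, we have $\bq=ax\cdot\bq^{-1}\cdot ax$. Substituting $\bq=\br\cdot x$, we obtain
$$\br=a\cdot\br^{-1}\cdot a=a\cdot\br\cdot a.$$
So $(a,a^{-1})$ belongs to the stabilizer
$$S=\{(g,h)\in G\times G~|~g\cdot\br\cdot h^{-1}=\br\},$$
which is a subgroup of $G\times G$, type-definable over $x,y$.

Since $\dim(a/x,y)=2$, the two projections of $S$ are type-definable subgroups of dimension at least 2. By Lemma \ref{lbad} they are both equal to $G$. Consequently the left and right stabilizers of $\br$ are normal in $G$. They are proper, since $\br$ is not generic, so they are trivial by Lemma \ref{lsimple}. Thus $S$ is the graph of an automorphism $\sigma$ of $G$. By compactness, $\sigma$ is definable over $x,y$.

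We have $\sigma(a)=a^{-1}$. The subgroup of fixed points of $\sigma^2$ contains $a$, so it has dimension at least 2, and $\sigma^2=1$. Finally, the elements of the abelian group $A_{by}$ which are inverted by $\sigma$ form a subgroup, definable over $x,y,b$. It contains the generic element $a$, so it is equal to $A_{by}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\sigma$ be given by Proposition \ref{proaut}, and let $A$ be a Borel subgroup inverted by $\sigma$. By Proposition \ref{proborel}, each element of $G$ has the form $t^g$ with $t\in A$. Its image $\sigma(t^g)=(t^{-1})^{\sigma(g)}$ is conjugate to its inverse. By Corollary \ref{correal}, $\sigma$ has no nontrivial fixed point.

Let $g\in G$. Then $\sigma$ inverts $g^{-1}\sigma(g)$, and therefore also its unique square root $r$. We get $\sigma(gr)=gr^2r^{-1}=gr$, so $g=r^{-1}$. Hence $\sigma$ inverts every element of $G$, and $G$ is abelian. This is a contradiction.
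\end{proof}

\section{Nilpotent Borel subgroups}\label{secnil}

In this section, all groups have finite Morley rank. A {\em Borel subgroup} now means a maximal definable connected solvable subgroup. A group is $U_2^\perp$ if it has no infinite elementary abelian 2-subgroup. A subgroup is {\em TI} if it meets its distinct conjugates trivially, and {\em almost self-normalizing} if it has finite index in its normalizer. An element is {\em strongly real} if it is a product of two involutions.

\begin{fait}\label{ffmr}
Let $G$ be an infinite connected group.
\begin{enumerate}
\item {\rm \cite{BBC07}} Every element of $G$ has an infinite centralizer.
\item {\rm \cite{BBC07,BC09,BN94}} If $G$ is $U_2^\perp$, then each involution lies in a 2-torus, and the maximal 2-tori are conjugate.
\item {\rm \cite{AB08,BN94}} The centralizer of a 2-torus $T$ is connected, and has finite index in $N_G(T)$.
\item {\rm \cite{BN94}} A definable automorphism of order at most 2 with finitely many fixed points inverts $G$.
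\item {\rm \cite{BN94}} The conjugates of a nontrivial definable, connected, TI and almost self-normalizing subgroup cover a generic subset of $G$.
\item {\rm \cite{ABC}} If $G$ is simple and not $U_2^\perp$, then it is algebraic over an algebraically closed field.
\end{enumerate}
\end{fait}

The next result is the Geometric Theorem of Deloro and Wiscons. Its proof uses the lines and planes of \S\ref{secproj}.

\begin{fait}[\cite{DW20}]\label{fDW}
Let $G$ be a connected $U_2^\perp$ group with involutions, and let $C<G$ be a definable, connected, TI and almost self-normalizing subgroup. Then some strongly real element of $G$ lies in no conjugate of $C$.
\end{fait}

Such pairs $C<G$ are studied further in \cite{ACD23}, which also exploits the fact that the elements outside the conjugates of $C$ tend to have their centralizers outside as well. We reduce the problem to this configuration by minimizing with respect to 2-tori, so the conjugacy of Borel subgroups never arises.

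\begin{prop}\label{procentral}
In a connected $U_2^\perp$ group with nilpotent Borel subgroups, every 2-torus is central.
\end{prop}

\begin{proof}
Let $G$ be a counterexample of minimal rank. Suppose that a 2-element $t$ is central modulo $Z(G)$. Then $g\mapsto[g,t]$ is a definable homomorphism onto a connected abelian 2-group of bounded exponent. This group is trivial, so $t$ is central. Hence $G/Z(G)$ is again a counterexample. By minimality $Z(G)$ is finite, and we may assume that $Z(G)=1$.

Let $T$ be a maximal 2-torus. We put $C=C_G(T)$ and $\Gamma=\bigcup_{g\in G}C^g$.

\medskip

{\em 1. The subgroup $C$ is proper, connected, TI and almost self-normalizing. Each involution $i$ lies in a unique conjugate $C_i$ of $C$, and $C_i=C_G^\circ(i)$.}

\medskip

If $1\neq c\in C\cap C^g$, then $T$ and $T^g$ lie in the proper subgroup $C_G^\circ(c)$. By minimality they are central in it, so $T=T^g$. Thus $C$ is TI, and $N_G(C)=N_G(T)$. For an involution $i\in T$, minimality likewise gives $C_G^\circ(i)=C$. The rest follows from Fact \ref{ffmr} (2) and (3).

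In particular, if an involution $i$ normalizes a conjugate $C^g\neq C_i$, then it has finitely many fixed points on $C^g$, and it inverts $C^g$.

\medskip

{\em 2. Let $x$ and $y$ be involutions with $s=xy\notin\Gamma$. Then $x$ inverts $C_G^\circ(s)$, and $C_G^\circ(s)\cap\Gamma=1$.}

\medskip

Suppose that $s$ commutes with a nontrivial element of $C_x$. Then $s$ normalizes $C_x$, and so does $y=xs$. We have $y\notin C_x$, since $s\notin\Gamma$. So $y$ inverts $C_x$, and commutes with $x$. Then $s^2=1$ and $s\in\Gamma$, a contradiction. Thus $C_G(s)\cap C_x=1$, and in the same way $C_G(s)\cap C_y=1$. By Fact \ref{ffmr} (4), both $x$ and $y$ invert $C_G^\circ(s)$.

Suppose now that $1\neq a\in C_G^\circ(s)\cap C^g$. Then $C^g$ differs from $C_x$ and from $C_y$. Both $x$ and $y$ invert $a$, so they normalize $C^g$, and they invert it. Therefore $s\in C_G(T^g)=C^g$, a contradiction.

\medskip

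{\em 3. Conclusion.}

\medskip

By Fact \ref{fDW}, there is a strongly real element $s=xy$ outside $\Gamma$. We choose it so that $A=C_G^\circ(s)$ has maximal rank. The group $A$ is infinite, and it is abelian by 2. Each nontrivial $a\in A$ lies outside $\Gamma$, and $a=x\cdot xa$ is strongly real. Since $A\leq C_G^\circ(a)$, maximality gives
$$C_G^\circ(a)=A\quad\text{for all } a\in A\setminus\{1\}.$$
Hence $A$ is TI. Its conjugates meet the generic set $\Gamma$ trivially, so they do not cover a generic set. By Fact \ref{ffmr} (5), the group $N=N_G^\circ(A)$ is strictly larger than $A$.

The involution $x$ normalizes $N$. It does not invert $N$, for then $N$ would be abelian and contained in $C_G^\circ(a)=A$. So $C_N(x)$ is infinite, and it contains an infinite definable connected abelian subgroup $H$. We have $H\leq C_x$.

The group $AH$ is connected and solvable, hence nilpotent. So its normal subgroup $A$ contains a nontrivial element $a$ centralized by $H$. Then $H\leq C_G^\circ(a)\cap\Gamma=A\cap\Gamma=1$, a contradiction.
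\end{proof}

\begin{proof}[Proof of Theorem \ref{thnil}]
Let $G$ be an infinite simple group with nilpotent Borel subgroups. It is not algebraic, so it is $U_2^\perp$ by Fact \ref{ffmr} (6). By Proposition \ref{procentral} it has no nontrivial 2-torus, and by Fact \ref{ffmr} (2) it has no involution.

Thus an infinite simple group with an involution has a definable connected subgroup which is solvable and not nilpotent. By Zilber's theorem \cite[Chapter 9]{BN94}, this subgroup interprets an algebraically closed field.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} T. Alt\i nel, A. V. Borovik and G. Cherlin, {\em Simple groups of finite Morley rank}, American Mathematical Society, 2008.

\bibitem{AB08} T. Alt\i nel and J. Burdges, {\em On analogies between algebraic groups and groups of finite Morley rank}, J. Lond. Math. Soc. {\bf 78} (2008), 213--232.

\bibitem{ACD23} T. Alt\i nel, L. J. Corredor and A. Deloro, {\em On quasi-Frobenius pairs of finite Morley rank}, arXiv:2305.00830.

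\bibitem{Ber86} Ch. Berline, {\em Superstable groups; a partial answer to conjectures of Cherlin and Zil'ber}, Ann. Pure Appl. Logic {\bf 30} (1986), 45--61.

\bibitem{BL86} Ch. Berline and D. Lascar, {\em Superstable groups}, Ann. Pure Appl. Logic {\bf 30} (1986), 1--43.

\bibitem{BBC07} A. Borovik, J. Burdges and G. Cherlin, {\em Involutions in groups of finite Morley rank of degenerate type}, Selecta Math. {\bf 13} (2007), 1--22.

\bibitem{BN94} A. Borovik and A. Nesin, {\em Groups of finite Morley rank}, Oxford University Press, 1994.

\bibitem{BP90} A. Borovik and B. Poizat, {\em Simple groups of finite Morley rank without nonnilpotent connected subgroups}, preprint deposited at VINITI, 1990.

\bibitem{BC09} J. Burdges and G. Cherlin, {\em Semisimple torsion in groups of finite Morley rank}, J. Math. Log. {\bf 9} (2009), 183--200.

\bibitem{Che79} G. Cherlin, {\em Groups of small Morley rank}, Ann. Math. Logic {\bf 17} (1979), 1--28.

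\bibitem{CT21} T. Clausen and K. Tent, {\em Mock hyperbolic reflection spaces and Frobenius groups of finite Morley rank}, arXiv:2104.10096.

\bibitem{Cor89} L. J. Corredor, {\em Bad groups of finite Morley rank}, J. Symbolic Logic {\bf 54} (1989), 768--773.

\bibitem{DW20} A. Deloro and J. Wiscons, {\em The geometry of involutions in ranked groups with a TI-subgroup}, Bull. Lond. Math. Soc. {\bf 52} (2020); arXiv:1901.04453.

\bibitem{Fre18} O. Fr\'econ, {\em Bad groups in the sense of Cherlin}, arXiv:1607.02994; published as {\em Simple groups of Morley rank 3 are algebraic}, J. Amer. Math. Soc. {\bf 31} (2018), 643--659.

\bibitem{Hru89} E. Hrushovski, {\em Almost orthogonal regular types}, Ann. Pure Appl. Logic {\bf 45} (1989), 139--155.

\bibitem{Nes89} A. Nesin, {\em Nonsolvable groups of Morley rank 3}, J. Algebra {\bf 124} (1989), 199--218.

\bibitem{Pil96} A. Pillay, {\em Geometric stability theory}, Oxford University Press, 1996.

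\bibitem{Poi83} B. Poizat, {\em Groupes stables, avec types g\'en\'eriques r\'eguliers}, J. Symbolic Logic {\bf 48} (1983), 339--355.

\bibitem{Poi87} B. Poizat, {\em Stable groups}, American Mathematical Society, 2001.

\bibitem{PW16} B. Poizat and F. O. Wagner, {\em Comments on a theorem by Olivier Fr\'econ}, arXiv:1609.06229.

\bibitem{Tent} K. Tent, {\em From the Cherlin-Zilber Conjecture via sharply 2-transitive groups to the Burnside problem}, arXiv:2606.18207.

\bibitem{Wag97} F. O. Wagner, {\em Stable groups}, Cambridge University Press, 1997.

\bibitem{Wag17} F. O. Wagner, {\em Bad groups}, arXiv:1703.01764.

\end{thebibliography}

\end{document}
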